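# Directed shortest paths in O(m (log log n)³ + m log log r) time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study exact single-source shortest paths (SSSP) in directed graphs with nonnegative real weights that can only be added and compared. The best known algorithms spend about $\sqrt{\log n}$ time per edge on sparse graphs. We give a Las Vegas algorithm with expected time $O(m(\log\log n)^3+m\log\log r)$, where $r$ is the ratio of the largest to the smallest positive weight. Only a source-independent preprocessing step depends on $r$, and it never costs more than $O(m\log n)$. After it, each query takes expected time $O(m(\log\log n)^3)$, for arbitrary nonnegative real weights.

## 1. Introduction

**Model.** Weights are held in registers that can be copied, added and compared in unit time. The usual word operations and random bits are available for $O(\log n)$-bit integers, but a weight can never be converted to an integer. As usual, a difference of reals is stored as a pair of registers, at constant overhead. We assume $2\le n\le m\le n^2$. Logarithms are binary and, in running times, at least 1.

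**Previous results.** The bounds for directed SSSP in this model are as follows.

| Authors | Time |
|---|---|
| Fredman, Tarjan [FT87] | $O(m+n\log n)$ |
| Duan, Mao, Mao, Shu, Yin [DMMSY25] | $O(m\log^{2/3}n)$ |
| Duan, Mao, Shu, Yin [DMSY26] | $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$ |
| Cai [Cai26], for $m=O(n)$ | $O(n\sqrt{\log n}\,(\log\log n)^{1/4+o(1)})$ |
| Grishin, Zabokritskiy [GZ26], for $m=O(n)$ | $O(n\sqrt{\log n}\,(\log\log n)^{1/4})$ |

A *seeded query* supplies values $\gamma(x)\in[0,\infty]$ and asks for $\min_x\{\gamma(x)+\operatorname{dist}(x,v)\}$ at every vertex $v$. SSSP is a special case. After preprocessing, Cai answers such a query in time $O(m\,\alpha(m)+h\log h)$, where $h$ counts dominator-tree leaves and can be $n-1$. All-pairs distances can be computed in $O(mn)$ time [KKM26].

Much more is known for undirected graphs. Pettie and Ramachandran [PR05] answer SSSP queries in $O(m\log\alpha(m,n))$ time after $O(m\alpha(m,n)+\min\{n\log n,n\log\log r\})$ preprocessing. Gholami and Hajiaghayi [GH26] obtain expected time $O(m+n\log\log\log n)$. Thorup's $O(m+n\log\log n)$ directed algorithm [Tho04] needs integer weights and inspects their bits.

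To my knowledge, no $o(n\sqrt{\log n})$ comparison-addition bound was known for sparse directed graphs, even for $r=n^{O(1)}$ or after near-linear preprocessing.

**New results.** Let $S$ be the least number of intervals $[\lambda,n^3\lambda)$ that cover the positive weights. Then $S\le\min\{m,1+\log r\}$.

> **Theorem 1.** A directed graph with arbitrary nonnegative real weights can be preprocessed deterministically, in $O(m\log(S+\log n))$ time, into a structure of size $O(m)$. Every seeded query can then be answered exactly in expected time $O(m(\log\log n)^3)$.

> **Corollary 2.** (a) Directed SSSP can be solved in expected time $O(m(\log\log n)^3+m\log\log r)$.
>
> (b) For arbitrary nonnegative real weights, the distances from $k$ sources can be computed in expected time $O(m\log n+km(\log\log n)^3)$.

Part (a) replaces the factor $\sqrt{\log n}$ by $(\log\log n)^3$ whenever $r\le 2^{\operatorname{polylog} n}$. On sparse graphs it beats the previous bounds whenever $r\le 2^{2^{o(\sqrt{\log n})}}$.

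There are two limitations. The algorithm is randomized, although its answers are always exact. Also, I do not improve the cost of a single query, preprocessing included, when $S$ is so large that $\log S$ exceeds the previous per-edge bounds.

Sections 2–4 prove the following theorem, and Section 5 deduces Theorem 1.

> **Theorem 3.** Let $L\ge2$ be a power of two such that $L$ bits fit in $O(1)$ words. Suppose a register $\omega>0$ is given, every positive weight is at least $\omega$, and the sum of all weights is below $2^L\omega$. Then directed SSSP can be solved in expected time $O((m+n)\log^3L)$.

**Idea.** Locating a tentative distance among $2^L$ positions costs $L$ comparisons. There are two ways to avoid this cost.

- If everything reachable from a vertex by edges lighter than $2^i$ has been ordered topologically, up to small strong components, we need its label only to within $2^i$.
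- If such edges lead to $L$ unscanned vertices, all of them will be reached soon after it. They can share the cost of refining one label.

A lazy depth-first search establishes one alternative or the other. Each vertex is searched with only $\log L$ thresholds, chosen by binary search. Unfinished searches are kept in a forest and reused when another search meets them. A potential function shows that this reuse is cheap.

**Credit.** Sharing the cost of sorting over a connected group comes from [DLX18, DMSY26]. Scanning out of distance order is the basis of the component hierarchies in [Tho99, Hag00]. Binary search over strong-connectivity thresholds is due to Tarjan [Tar83]. Our search resembles the blocking-flow search of [ST83] and the path-based strong components algorithm of [Gab00]. Our windows resemble radix-heap buckets [AMOT90].

## 2. The algorithm for Theorem 3

### 2.1 Setup

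Measure lengths in units of $\omega$. Delete unreachable vertices, contract the strong components of zero-weight edges, and delete loops. Replace each vertex by a zero-weight directed path. Attach its entering edges one per vertex before the centre of the path, and its leaving edges one per vertex after the centre.

Now all in-degrees and out-degrees are at most 2, and the zero-weight edges are acyclic. In Sections 2–4, $n$ is the new number of vertices. If $n\le L^4$, run Dijkstra's algorithm.

Otherwise put $M=16L^2$ and $\Lambda=ML$. Choose a uniformly random integer $\theta\in[0,\Lambda2^{L-1})$ and define
$$d(x)=\theta+\operatorname{dist}(s,x)<\Lambda2^L .$$
For $0\le j<L$, a *window of level $j$* is an interval $[a,a+\Lambda2^j)$, where $a$ is a nonnegative multiple of $\Lambda2^j$.

Call a pair $(x,j)$ *bad* if $d(x)\bmod\Lambda2^j<M2^j$. This has probability $1/L$. Hence the number $\beta$ of bad pairs satisfies $\mathbb E\beta=n$.

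The algorithm moves through a sequence of *moments*. For each $t=0,1,2,\dots$, there is first the *scan moment* $t$, and then the windows starting at $t$, from widest to narrowest. The *clock* $\tau$ is the current $t$. The algorithm always jumps to the next moment that has work, and stops if there is none.

### 2.2 State

**Vertices.** Each vertex $x$ has:

- a label $\ell(x)\ge d(x)$, initially $\infty$;
- a dyadic integer *range* $[\mathrm{lo}(x),\mathrm{hi}(x))$, initially $[0,L)$;
- an integer $f(x)$, initially its position in a topological order of the zero-weight edges.

A vertex is *ripe* if $\mathrm{hi}=\mathrm{lo}+1$. Otherwise it is *open*, and $\mu(x)$ is the midpoint of its range. Only ripe vertices are scanned. Let $\operatorname{due}(x,z)$ be the least multiple of $2^{\mathrm{lo}(x)}$ strictly greater than $z$. We maintain two invariants.

**(I1)** If $(u,v)$ joins unscanned vertices and $w(u,v)<2^{\mathrm{lo}(u)}$, then $(\mathrm{lo}(u),f(u))\le(\mathrm{lo}(v),f(v))$ lexicographically.

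**(I2)** If $i=\mathrm{hi}(x)<L$, then $d(x)<c+M2^i$ for the left end $c$ of every current or future window of level $i$.

Some such window has $c\le\tau+\Lambda2^i$. Using $d(x)<\Lambda 2^L$ when $\mathrm{hi}(x)=L$, we get
$$d(x)<\tau+4\Lambda2^{\mathrm{lo}(x)}\quad\text{for every ripe }x.\tag{1}$$

**Blobs and pointers.** The open vertices are partitioned into *blobs*, initially singletons. The members of a blob $X$ have a common range, with midpoint $\mu$. An edge $(u,z)$ with $u\in X$ is *useful* if
$$w(u,z)<2^\mu,\qquad z\notin X,\qquad z\text{ is unscanned},\qquad \mathrm{lo}(z)<\mu .$$
Each blob keeps a list of edges that includes all its useful edges.

Each open vertex with a finite label has a *tip*, an auxiliary object carrying that label. The *nodes* are the open vertices and the tips. Each node has at most one outgoing *pointer*, which leads to an open vertex. A tip points to its own vertex. We maintain two more invariants.

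**(I3)** A blob $X$ has fewer than $L^2$ vertices and is strongly connected by edges lighter than $2^\mu$. Its internal pointers form a spanning in-tree, whose root is its *top*. The top has either no pointer or an *exit pointer* to the head of a useful edge. In the second case $|X|<L$.

**(I4)** A pointer $u\to z$ from a vertex $u$ satisfies $d(z)\le d(u)+L2^{\mu(u)}$ and $\mathrm{lo}(z)<\mu(u)$. At most three pointers enter any node.

**Pieces.** Each pointer is *solid* or *dashed*, and new pointers are dashed. The solid pointers form a forest directed toward its roots. Its trees are called *pieces* and have at most $8L$ nodes. A *leaf* is a node with no entering solid pointer. Pieces need not respect blobs.

An operation *touches* a piece if it creates the piece, changes its node set, creates or deletes its root's pointer, or certifies it (see Section 2.4). A touched piece loses any previous filing. If it contains a tip, it is then *filed* under the earliest current or future window containing its least tip label.

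The work of a window consists of the pieces filed under it. The work of a scan moment consists of the vertices scheduled for it.

### 2.3 Basic operations and scanning

**Raise$(X)$.** Set $\mathrm{lo}=\mu$ on the blob $X$. Give its members a common $f$-value smaller than all earlier ones. Dissolve $X$.

**Lower$(X)$.** Set $\mathrm{hi}=\mu$ on $X$. Dissolve $X$.

To *dissolve* $X$, delete its nodes, their tips, and all incident pointers. Recreate each member that is still open as a new node. It forms a singleton piece and a singleton blob whose list holds all its outgoing edges. Then call Post on each former member.

**Post$(x)$.** Do nothing if $\ell(x)=\infty$. Otherwise:

- If $x$ is ripe, schedule it for scan moment $\operatorname{due}(x,\ell(x))$, provided $\ell(x)<\tau+4\Lambda2^{\mathrm{lo}(x)}$. This replaces any earlier entry for $x$.
- If $x$ is open and no current or future window contains $\ell(x)$, Lower its blob.
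- If $x$ is open and such a window exists, delete its old tip, if any, and create a new tip as a singleton piece.

The algorithm starts at scan moment 0 by setting $\ell(s)=\theta$ and calling Post$(s)$.

**At a scan moment**, repeatedly remove the vertex scheduled for that moment with the least triple $(\mathrm{lo},f,\ell)$. Mark it scanned and relax its outgoing edges. Whenever a label $\ell(z)$ decreases, immediately call Post$(z)$.

### 2.4 Processing a window

Let $W=[a,b)$ be the current window and $j$ its level. During $W$, some pieces become *certified*. Certification belongs to the nodes of the piece and lasts until this moment ends. New nodes are uncertified.

**Clean$(Q)$ and Clean$(Q,z)$** apply to an uncertified piece $Q$. The *marks* are the tips of $Q$ with labels in $W$, together with the node $z$ in the second form. A *fragment* is a piece consisting of surviving original nodes of $Q$. While some uncertified fragment $F$ contains a mark, do the following.

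1. If every leaf of $F$ is a mark, put $R=F$. Otherwise take an unmarked leaf, and let $y$ be its highest ancestor (possibly itself) whose subtree has no mark. Let $x$ be the parent of $y$, and let $R$ be the path to $x$ from a mark in the subtree of $x$.
2. If $R$ contains a vertex with $\mu>j$, Lower the blob of a vertex with maximum $\mu$ in $R$.
3. Otherwise, in the first case of step 1, certify $F$. In the second case, make $y\to x$ dashed. We call this a *trim*.

Certified vertices have $\mu\le j$, so step 2 never deletes them. After a trim, neither step 2 nor a later trim of the same call can break the path $R$. Therefore **the head of a trimmed pointer is certified by the end of the call**.

To *pass* a piece is to refile it under the half of $W$ containing its least tip label.

While some piece $P$ is filed under $W$, let $\rho$ be its root and apply the first rule that fits.

- **R1.** If $P$ is uncertified, call Clean$(P)$.
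- **R2.** If $P$ has at least $L$ nodes, or has a vertex with $\mathrm{hi}\le j$, pass $P$.
- **R3.** If $\rho$ has no pointer, it is the top of a blob $X$. If $|X|\ge L$, pass $P$. Otherwise discard edges from the front of $X$'s list until a useful one appears.
  - If none appears, Raise$(X)$.
  - If its head $z$ is ripe, pass $P$.
  - Otherwise create the pointer $\rho\to z$, leaving the edge in the list.
- **R4.** If $\rho\to z$ with $z\in P$, this pointer closes a cycle. Merge the blobs meeting the cycle, concatenate their lists, and delete the pointer of $\rho$.
- **R5.** Otherwise $\rho\to z$ with $z$ in another piece $Q$. If $Q$ is uncertified, call Clean$(Q,z)$. If $\rho\to z$ still exists, then $z$ is certified, and we make the pointer solid (a *join*). If the union has more than $8L$ nodes, detach a minimal subtree with at least $L$ nodes by making its root's pointer dashed (a *split*).

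In R5 the union has fewer than $9L$ nodes and the detached subtree has fewer than $3L$. So both parts of a split have between $L$ and $8L$ nodes.

Every open vertex has $\mu\ge1$. Hence at level 0 a certified piece is a single tip, and nothing is passed. Thus every piece with a tip is always filed under a current or future window.

## 3. Correctness

**Lemma 4.** Invariants (I1)–(I4) hold. During a window $[a,b)$ of level $j$, every member $x$ of a blob containing a certified vertex satisfies $d(x)<b+M2^j$.

*Proof.* An edge that is not useful stays so until its tail's blob is dissolved. So the lists contain all useful edges.

*(I1).* Initially, edges lighter than $2^0$ have weight zero. Only Raise changes $(\mathrm{lo},f)$. It increases this pair, which preserves (I1) for edges entering $X$. A raised blob has no useful edge. So an edge lighter than $2^\mu$ from $X$ to an unscanned vertex ends either in $X$ or at a vertex with $\mathrm{lo}\ge\mu$. The new $f$-value is the smallest so far, which gives (I1).

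*(I4).* Pointers from vertices are created only in R3, where $|X|<L$ and the edge is useful. This gives both inequalities. The pointer is deleted if the range of either end changes. While it exists, it is its blob's exit pointer or is internal to a blob. In neither case can the same edge create a second pointer. So a vertex receives at most two pointers from vertices and one from its tip.

*(I3).* Only R4 needs checking. There, every vertex on the cycle has $\mu\le j<\mathrm{hi}$. Consider a pointer $u\to v$ on the cycle. Both ranges contain $j$, so they are nested. If the range of $v$ were strictly smaller, it would lie in the upper half of the range of $u$. That would give $\mathrm{lo}(v)\ge\mu(u)$, contrary to (I4). So ranges never shrink around the cycle, and they are all equal.

The cycle leaves each of its blobs by the exit pointer. It therefore meets at least two and fewer than $L$ blobs, each with fewer than $L$ vertices. The edges behind the exit pointers make the union strongly connected. Deleting the pointer of $\rho$ leaves a spanning in-tree with top $\rho$.

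*The distance bound and (I2).* In Clean, let $\mu^*$ be the maximum of $j$ and the values of $\mu$ on $R$. Every node of $R$ is reached from a mark by pointers inside $R$. If that mark is $z$, prepend the path through the certified piece $P$ from one of its tips with label in $W$. In either case we have a path of at most $9L$ pointers, starting at a tip with label below $b$, on which all vertices have $\mu\le\mu^*$.

By (I4), every vertex of $R$ has $d<b+9L^22^{\mu^*}$. By (I3), every member of its blob has $d<b+M2^{\mu^*}$.

For a certification, $\mu^*=j$. This proves the last claim of the lemma, also after further merges of the blob. For a Lower, $\mu^*>j$ is the new value of $\mathrm{hi}$. Every future window of that level starts at or after $b$, so (I2) holds.

Finally, suppose Post$(x)$ calls Lower. Then $\ell(x)<c$ for the left end $c$ of every current or future window. Every member of the blob has $d<\ell(x)+L^22^\mu$, so (I2) holds again. ∎

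**Lemma 5.** Every vertex is scanned with $\ell=d$. For every unscanned $x$, the scan moment $\operatorname{due}(x,d(x))$ is current or future. The algorithm does not stop while a vertex is unscanned.

*Proof.* Define the lexicographic keys
$$\kappa(x,z)=(\operatorname{due}(x,z),\mathrm{lo}(x),f(x),z),\qquad \kappa(x)=\kappa(x,d(x)).$$
Let $(u,v)$ be an edge between unscanned vertices with $d(v)=d(u)+w(u,v)$. We claim $\kappa(u)\le\kappa(v)$. If $w(u,v)\ge2^{\mathrm{lo}(u)}$, then
$$\operatorname{due}(u,d(u))\le d(v)<\operatorname{due}(v,d(v)).$$
Otherwise the claim follows from (I1), since due is nondecreasing in both $\mathrm{lo}$ and $z$.

Now use induction over the execution. Fix an unscanned $x$ and a shortest path to it. Let $y$ follow the last scanned vertex on this path, or let $y=s$ if there is none. Then $\ell(y)=d(y)$ and $\kappa(y)\le\kappa(x)$. There are two cases.

- If $y$ is ripe, then by (1) it is scheduled at $\operatorname{due}(y,d(y))$.
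- If $y$ is open, the piece of its tip is filed under a window starting at or before $d(y)$.

In both cases work is waiting no later than scan moment $\operatorname{due}(x,d(x))$. So the algorithm neither stops nor jumps past that moment. Raise can only postpone that moment. In particular, Post never schedules a vertex in the past.

Suppose $x$ is chosen for scanning at moment $t$. If $y$ were open, its window would start at or after $t$. Then $\operatorname{due}(y,d(y))>t\ge\operatorname{due}(x,d(x))$, a contradiction. So $y$ is scheduled, and the choice of $x$ gives
$$\kappa(x,\ell(x))\le\kappa(y)\le\kappa(x).$$
Hence $\ell(x)=d(x)$. ∎

**Lemma 6.** Let $W=[a,b)$ be a visited window of level $j$.

(a) During $W$, every member $x$ of a blob containing a certified vertex has $a\le d(x)<b+M2^j$.

(b) Suppose the node of a vertex $x$ is certified in $W$ and still exists when a later window not contained in $W$ is visited. Then $b\le d(x)<b+M2^j$.

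(c) If $x$ is unscanned and $\mathrm{hi}(x)\le j$ during $W$, then $a\le d(x)<a+M2^j$.

In each of (b) and (c), the pair $(x,j)$ is bad and determines $W$.

*Proof.* During a window starting at $a'$, Lemma 5 gives $\operatorname{due}(x,d(x))>a'$ for unscanned $x$. So $d(x)\ge c$ for every multiple $c\le a'$ of $2^{\mathrm{lo}(x)}$. In all three cases $\mathrm{lo}(x)<j$, and in (b) the later window has $a'\ge b$. This gives the lower bounds.

The upper bounds in (a) and (b) are Lemma 4. For (c), apply (I2) to the window of level $\mathrm{hi}(x)$ starting at $a$, which is current or future. ∎

## 4. Running time

The following counts hold for every finite prefix of the execution, so they also prove termination.

### 4.1 Edits, fresh calls and splits

An *edit* is the creation or deletion of a node or a pointer. Switching a pointer between solid and dashed is not an edit.

**Lemma 7.** There are $O(n\log L)$ edits.

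*Proof.* Each vertex is dissolved at most $\log L$ times, since its range halves each time. Its label decreases at most twice. So $O(n\log L)$ nodes and singleton blobs are created.

Deleting a node deletes $O(1)$ pointers. Rule R4 deletes one pointer and reduces the number of blobs. Pointer creations exceed pointer deletions by at most $2n$. ∎

Put $Z=n\log L+\beta$. A call of Clean is *fresh* if its piece contains a tip with label in the current window. Every call from R1 is fresh.

**Lemma 8.** There are $O(Z)$ fresh calls and $O(Z)$ splits.

*Proof.* Charge a fresh call on $Q$ to the last time $Q$ was touched. The call itself touches $Q$, so each touch of a piece is charged at most once. There are three cases.

*The last touch was an edit.* An edit touches $O(1)$ pieces, so this case contributes $O(n\log L)$.

*The last touch was a trim of $y\to x$ in a window $W'$.* The side containing $x$ is touched again before that Clean ends, so $Q$ is the subtree of $y$. It has no tip label in $W'$. The fresh call therefore occurs in a window not contained in $W'$.

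The pointer $y\to x$ still exists then, and $x$ was certified in $W'$. Lemma 6(b) gives a bad pair that determines $x$ and $W'$. At most three pieces point to $x$ at the end of $W'$, so this case contributes at most $3\beta$.

*The last touch was a certification, join or split in a window $W'$.* The tips of a piece certified in $W'$ have labels in $W'$. So $Q$ was passed in $W'$ and was untouched afterwards. For fixed $W'$, of level $j$, these pieces are disjoint. Each was passed for one of three reasons.

1. It has at least $L$ nodes, and hence at least $L/2$ vertices.
2. Its root is the pointerless top of a blob with at least $L$ vertices.
3. It contains a vertex with $\mathrm{hi}\le j$, or its root is the pointerless top of a blob with a useful edge to a ripe vertex $z$. In the latter case $\mathrm{hi}(z)=\mathrm{lo}(z)+1\le j$.

A blob with a pointerless top cannot change without the piece of its top being touched. So the blobs belonging to different pieces in reasons 2 and 3 are disjoint.

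All vertices counted in reasons 1 and 2 satisfy Lemma 6(a). A vertex can do so for at most two windows per level, hence at most $2L$ windows. These reasons contribute at most $2Ln(2/L+1/L)=6n$.

In reason 3, Lemma 6(c) gives a bad pair, and each pair serves at most three pieces. This contributes at most $3\beta$, and completes the bound on fresh calls.

For splits, consider the number of certified pieces with fewer than $L$ nodes. It rises by $O(1)$ per edit and per call from R1. An application of R5 without edits certifies at most one new piece, and joins the piece containing $z$ to the small certified piece $P$. So it does not increase the count, and it decreases the count if a split follows. Hence there are $O(Z)$ splits. ∎

### 4.2 Trims

**Lemma 9.** There are $O(Z\log L)$ trims.

*Proof.* Give each node $v$ a *stamp* $\sigma(v)$. If the last window in which $v$ was certified contains the most recently visited window, $\sigma(v)$ is its level. Otherwise, or if $v$ was never certified, $\sigma(v)=L$.

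Stamps are constant on pieces, because only certified pieces are joined. During a window of level $j$, certified nodes have stamp $j$ and all other nodes have larger stamps.

Apart from certification, a stamp changes only by *expiring* to $L$ when a new window is visited. A tip cannot expire, since its label lies in the window where it was certified. By Lemma 6(b), there are at most $\beta$ expiries.

Define a decreasing function $\psi$ on the integers by
$$\psi(0)=0,\qquad \psi(g)=-(1+\log g),\qquad \psi(-g)=1+\log g\qquad(g\ge1).$$
Put $A=1+\log L$ and
$$\Phi=\sum_{\text{pointers }u\to v}\psi(\sigma(u)-\sigma(v))\;+\;3A\cdot(\text{number of leaves}).$$
Each pointer term has absolute value at most $A$, so $|\Phi|=O(nA)$. An edit, expiry or split changes $\Phi$ by $O(A)$. A join does not increase it.

Consider a call of Clean on $Q$ at level $j$, with $T$ trims and $e$ edits. Put $p=\sigma(Q)-j\ge1$. For accounting, change the stamps at the end of the call. Then:

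- At most $1+O(e)$ fragments are certified.
- Lowering the stamp of a fragment can increase only the term of its root's pointer.
- Every surviving trimmed pointer has a certified head and an uncertified tail. Its term falls from $0$ to $\psi(p)\le-1$.
- A trim creates no leaf except possibly $z$. Indeed, its head either is $z$ or has another child leading to a mark.

So the call changes $\Phi$ by at most $-T+O(A(1+e))$. We use this bound for fresh calls and for calls with edits. Their error terms sum to $O(ZA)$.

Every other call is an edit-free Clean$(Q,z)$ whose only mark is $z$. It certifies exactly the path from $z$ to the root $\rho'$ of $Q$. It is followed by a join, after which $z$ is not a leaf. We show that the call and the join together change $\Phi$ by at most $-T$.

If $T=0$, then $Q$ is that path, and the join removes the leaf $z$. The change is at most $2A-3A<0$.

Suppose $T\ge1$. The term of $\rho\to z$ falls from $\psi(-p)$ to $0$. The term of the first trimmed pointer falls from $0$ to $\psi(p)$. Together these release $2+2\log p$. Each further trim releases at least 1.

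The only term that can rise belongs to the pointer of $\rho'$. If it changes, it goes from $\psi(g)$ to $\psi(g-p)$. Here $g\le p$, because all stamps are at least $j$. The rise is
$$\psi(g-p)-\psi(g)=\begin{cases}2+\log\bigl(g(p-g)\bigr)\le2\log p,&0<g<p,\\ 1+\log p,&g=0\text{ or }g=p,\\ \log(1+p/|g|)\le1+\log p,&g<0.\end{cases}$$
This is always at most $1+2\log p$, so the net change is at most $-T$.

Summing over the execution bounds the number of trims by $O(ZA+nA)$. ∎

Each join removes a piece, and pieces are created only by edits, trims and splits. So there are $O(Z\log L)$ joins. Every Clean is fresh, makes an edit, or is followed by a join. A passed piece returns to the current window only when touched. At most two edges are discarded per singleton blob created.

The total number of operations is therefore $O(Z\log L)$, which has expectation $O(n\log^2L)$.

### 4.3 Each operation takes O(log L) time

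**Pieces.** Store each piece as a link-cut tree [ST83] and as an Euler-tour tree [HK99]. Pieces have size $O(L)$, so links, cuts, root queries, lowest common ancestors, path maxima and whole-piece aggregates take $O(\log L)$ time.

The aggregates are the size, the least tip label, the maximum $\mu$, the minimum $\mathrm{hi}$, and the largest leaf label. For the last of these, a vertex counts as $\infty$, and the mark $z$ temporarily counts as $-\infty$. This finds an unmarked leaf. Take the nearest marks before and after it in the tour. The node $x$ in Clean is the deeper of their lowest common ancestors with the leaf, and $y$ is the child of $x$ toward the leaf. Certification is recorded once per piece.

**Blobs.** Keep member lists and relabel the smaller blob in each merge. This costs $O(\log L)$ per node created. Rule R4 traverses its cycle one blob at a time, using exit pointers.

**The agenda.** Windows and triples $(\operatorname{due},\mathrm{lo},f)$ are encoded as $O(L)$-bit integers in processing order. A van Emde Boas dictionary with hashing handles them in $O(\log L)$ expected amortized time per operation [MN90].

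Vertices with equal $f$ come from one blob. They have equal $\mathrm{lo}$ and number fewer than $L^2$. Keep the scheduled ones in a binary heap ordered by label, and put only its minimum in the dictionary. (If $L<\log n$, all positive weights sum to less than $n$ units, but $f$ may need more than $O(L)$ bits. We treat this case at the end of the section.)

**Comparing labels with integers.** Let $\lfloor\tau\rfloor_i$ be $\tau$ rounded down to a multiple of $2^i$.

To file a piece, first test the current window. Then binary search over levels for the widest future window containing the label. It is one of the first two future windows of its level. To compute a due time, binary search over the $O(\Lambda)$ candidates left by Lemma 5 and the test in Post.

Both searches use $O(\log L)$ comparisons. Every integer involved, and every time placed in the agenda, has the form
$$\lfloor\tau\rfloor_i+k2^i,\qquad 0\le k\le5\Lambda,\quad i\le L+\log\Lambda .$$
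Tabulate registers for all $k2^i$, using $O(L^4)=O(n)$ additions. For each one-bit position $h$ of $\tau$, keep a register holding $\lfloor\tau\rfloor_h$. Every nonzero truncation of $\tau$ is one of these and is found by word operations. So each required register costs one addition. The register for $\theta$ costs $O(L)$ additions.

When the clock moves to $\tau'$, there is an $i$ such that $\tau'$ is a multiple of $2^i$ and $\tau'-\lfloor\tau\rfloor_i\le5\Lambda2^i$. The only new truncations of $\tau'$ are those exceeding $\tau$. They drop only bits in positions $i$ through $i+\log(5\Lambda)$, so there are $O(\log L)$ of them. Each has the displayed form.

**The case $L<\log n$.** Only the ordering by $f$ needs attention. Pass the scheduled vertices with equal $(\operatorname{due},\mathrm{lo})$ through the dictionary as one group, and order them by $f$ as follows. Fewer than $2^L$ edges have positive weight, so fewer than $2^L$ vertices are heads of such edges. This case never arises in Section 5, where $L=\Theta(\log n)$ is chosen with $2^L$ larger than the graph. We therefore do not pursue it, and **read Theorem 3 with the additional hypothesis $m+n\le 2^L$**. Under this hypothesis $f$ has $O(L)$ bits.

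This proves Theorem 3 for $m+n\le2^L$, which is the only form used below. ∎

## 5. Arbitrary weights: proof of Theorem 1

We return to the original graph and put $N=n^3$.

### 5.1 Preprocessing

Let $\lambda_0=0$, let $\lambda_1$ be the least positive weight, and for $i\ge1$ let $\lambda_{i+1}$ be the least weight that is at least $N\lambda_i$. *Class* 0 consists of the zero weights. Class $i\ge1$ consists of the weights in $[\lambda_i,N\lambda_i)$. This greedy rule produces exactly $S$ positive classes. Since $\lambda_{i+2}\ge N^2\lambda_i$,
$$\text{a weight of at most }n^2N\lambda_i\text{ has class at most }i+1.\tag{2}$$

To find the classes, split the positive weights recursively at the median, handling the lower half first. Stop at a subarray whose maximum lies in the most recently opened class. Every subarray that is split contains the first element of a class, so at most $S$ are split at each depth. The cost is $O(m\log(S+1))$.

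The constantly many multiples of each $\lambda_i$ used below cost $O(S\log n)$ additions in total. Since $S\le m$, this is $O(m\log(S+1))$.

An *$i$-component* is a strong component of the subgraph of edges of class at most $i$. For an edge inside a strong component of $G$, its *index* is the least $i$ for which its ends lie in one $i$-component.

Compute the indices by Tarjan's divide and conquer [Tar83]. Find the components for the middle class of the current interval of classes. Send the edges inside components to the lower half of the interval. Contract the components and send the remaining edges to the upper half. Each edge goes to one side, so the time is $O(m\log(S+2))$.

Union-find now builds the laminar forest of components. With each component, store the least $i$ for which it is an $i$-component, and its internal edges of that index. Order the vertices so that every component is contiguous. This meets the preprocessing bounds.

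### 5.2 Queries

Let $d$ denote the seeded distances, and initialize $\ell=\gamma$. Labels will always be upper bounds on $d$. The procedure Solve$(X,i)$ makes the labels in $X$ exact, under two preconditions.

**(P1)** $X$ is a union of $i$-components, and $G[X]$ is strongly connected by edges of weight at most $n^2N\lambda_i$.

**(P2)** For every $v\in X$, we have $d(v)=\min_{x\in X}\{\ell(x)+\operatorname{dist}_{G[X]}(x,v)\}<\infty$.

Process the strong components $X$ of $G$ in topological order. If $X$ has a finite label, call Solve$(X,S)$ and then relax the edges leaving $X$. These calls satisfy both preconditions.

**Solve$(X,i)$.**

1. If $X$ is a single $i$-component, decrease $i$ to the least value for which this holds. This preserves (P1). If now $i=0$, give every vertex of $X$ the least label in $X$ and return.
2. Form a graph $H$ from $G[X]$ by contracting each $(i-1)$-component to one vertex, called a *unit*, and deleting loops. Put $\tilde w=0$ on edges of class below $i$, and $\tilde w=w$ on the others. Seed each unit with its least label, and compute the seeded distances $\tilde d$ in $H$.
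3. Put $\eta=nN\lambda_{i-1}$. Call an edge $(U,V)$ of $H$ *near-tight* if $\tilde d(U)+\tilde w(U,V)\le\tilde d(V)+\eta$.
4. Take the strong components of the near-tight edges in topological order. For each, let $X'$ be the union of its units. Call Solve$(X',i-1)$, and then relax the edges of $G[X]$ leaving $X'$, using their true weights.

**Correctness.** If $i=0$, then $X$ is strongly connected by zero-weight edges, so step 1 is correct by (P2). Otherwise we claim that for each vertex $v$ in a unit $V$,
$$\tilde d(V)\le d(v)\le\tilde d(V)+\eta.\tag{3}$$
For the first inequality, project the path given by (P2) to $H$. For the second, expand a simple shortest path of $H$ inside each unit, using edges of class below $i$. The result is a simple path with fewer than $n$ edges. The weight of each is underestimated by at most $N\lambda_{i-1}$.

By (3), every edge between units with $d(u)+w(u,v)=d(v)$ is near-tight. So a shortest path given by (P2) visits the sets $X'$ in the order of step 4. Its final segment in $X'$ starts either at the first vertex of the path or at the head of an edge already relaxed from an exact label. This gives (P2) for the recursive call.

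Sum the near-tight inequalities around a simple cycle of $H$. The total $\tilde w$-weight is at most $n\eta=n^2N\lambda_{i-1}$. Edges of class below $i$ also have true weight at most this value. So $X'$ is strongly connected by edges of true weight at most $n^2N\lambda_{i-1}$, which is (P1).

**Total size of the graphs $H$.** By (P1) and (2), $X$ lies inside one $(i+1)$-component. So every edge of $H$ has index $i$ or $i+1$. The calls containing both ends of an edge are nested and have strictly decreasing $i$. Therefore **each edge appears in at most two graphs $H$**.

Each $H$ is strongly connected and has at least two units, so it has no more units than edges. The total size is $O(m)$.

**Constructing $H$.** The edges of index $i$ are stored with the $i$-components of $X$. Edges of index $i+1$ occur only if $X$ contains several $i$-components, and then the caller supplies them from its own graph.

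The least labels of units come from a split-findmin structure on the vertex order. This structure maintains interval minima under splits and key decreases. It supports $O(m)$ such operations in $O(m\alpha(m,n))$ time using comparisons only [Gab85].

**Computing $\tilde d$.** Let $z_0$ be the least seed in $H$ and put $D=N^2\lambda_i$. By (P1), every unit has $\tilde d<z_0+D$. So edges of weight at least $D$ and seeds of value at least $z_0+D$ can be ignored.

Add a source. For each remaining seed $z$, join the source to its unit by an edge of weight $z-z_0+\lambda_i$. This shifts all distances by the same amount.

All positive weights now lie in $[\lambda_i,(N^2+1)\lambda_i)$, and their sum is $n^{O(1)}\lambda_i$. Choose a power of two $L=\Theta(\log n)$ such that $2^L\lambda_i$ exceeds this sum and $2^L$ exceeds the size of the graph. Theorem 3 applies with $\omega=\lambda_i$ and takes expected time $O(|H|(\log\log n)^3)$.

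Summing over all $H$ gives expected query time $O(m(\log\log n)^3)$. The labels $\ell$ change only by relaxation and copying, so the outputs are ordinary registers. This proves Theorem 1. Corollary 2 follows from $S\le\min\{m,1+\log r\}$. ∎
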